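# $\aleph_\omega$ can be a Rowbottom cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if an extendible cardinal is consistent, then so is ZFC + GCH + "$\aleph_\omega$ is Rowbottom". In particular, $\aleph_\omega$ can be a Jónsson cardinal.

## 1. Introduction

A cardinal $\lambda$ is *Jónsson* if every structure of size $\lambda$ in a countable language has a proper elementary substructure of size $\lambda$. A cardinal $\lambda>\omega_1$ is *Rowbottom* if for every $\gamma<\lambda$ and $F:[\lambda]^{<\omega}\to\gamma$ there is $X\subseteq\lambda$ of size $\lambda$ such that $F''[X]^{<\omega}$ is countable. Rowbottom cardinals are Jónsson [10, §8].

No $\aleph_n$ is Jónsson [4]. Whether $\aleph_\omega$ can be Jónsson has been open since the 1960s; see [5] and [7, §8] for recent discussions.

**Theorem.** *If ZFC with an extendible cardinal is consistent, then so is ZFC + GCH + "$\aleph_\omega$ is Rowbottom".*

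In this model $\aleph_\omega$ is the least Jónsson cardinal, and $(\aleph_\omega,\aleph_n)\twoheadrightarrow(\aleph_\omega,\aleph_0)$ holds for every $n$.

**Previous results.** Prikry [13] obtained a Rowbottom cardinal of cofinality $\omega$, but it is a limit of inaccessibles. Apter [3] made $\aleph_\omega$ Rowbottom in a model without the axiom of choice.

In ZFC, the known approximations at the $\aleph_n$ are Chang conjectures of finite length. Foreman [9], extending Kunen's method [11], obtained $(\aleph_3,\aleph_2,\aleph_1)\twoheadrightarrow(\aleph_2,\aleph_1,\aleph_0)$ from a 2-huge cardinal. Eskew and Shioya [8] simplified his proof, and recall the "ghost coordinates" that obstruct its extension. Eskew and Hayut [6] obtained non-overlapping Chang conjectures of any one prescribed finite length from subcompact cardinals. As a lower bound, Adolf [1] showed that $0^{\P}$ exists if $\aleph_\omega$ is Jónsson.

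**Method.** We start from the capturing method that Adolf and Ben-Neria [2] developed for mutual stationarity. (They mention the Jónsson problem as background.) In their method, each requirement is captured by generators of some measure Rudin–Keisler above a fixed normal measure. The capturing measures need not cohere, and the forcing uses only their common projection. The generators are added to a structure block by block, without changing its lower part.

Section 2 adapts this idea. The common projection becomes a fixed sequence of cardinals, and each block adds the whole range of a capturing embedding. This lets the final set have full cardinality.

The main new ingredient is a collapse compatible with these end-extensions (Sections 3 and 4). Each level is a Lévy collapse reduced modulo a filter, and the filter is generated by the requirements that certain conditions be master conditions. The difficulty is to show that these filters are proper. We arrange the embeddings according to the binary expansions of the levels, which makes this a finite induction (Lemma 6).

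We also borrow the idea of master conditions from Silver and Kunen, and term forcing and the application of one embedding to another [12] from Laver. The counterexample argument in Lemma 1 follows [6].

Besides standard facts on forcing and large cardinals, we use Tsaprounis's theorem [14] that GCH can be forced while preserving an extendible cardinal. So **assume that $V$ satisfies GCH and that $\kappa_0$ is extendible**. Thus $\kappa_0$ is supercompact, and for every $\eta>\kappa_0$ there is an elementary $j:V_\eta\to V_{\eta'}$ with critical point $\kappa_0$ and $j(\kappa_0)>\eta$.

The letters $m,m',m_0$ always denote powers of $2$. The *digits* of a natural number are the powers of $2$ in its binary expansion.

## 2. Capturing and end-extension

Given increasing inaccessibles $\langle\kappa_i:i<\omega\rangle$, write
$$\mathcal K_i=H(\kappa_i^+),\qquad \mathcal H_i=H(\kappa_i^{++}),\qquad \vec\kappa_m=(\kappa_0,\dots,\kappa_{m-1}).$$
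Let $b\ge0$ be a multiple of $2m$. A *$(b,m)$-embedding* is an elementary map $k:\mathcal H_{b+m-1}\to\mathcal H_{b+2m-1}$ with critical point $\kappa_b$ such that $k(\kappa_i)=\kappa_{i+m}$ for $b\le i<b+m$.

**Lemma 1 (capturing).** *There is an increasing sequence of inaccessibles $\langle\kappa_i:i<\omega\rangle$, starting with $\kappa_0$, such that for every $m$:*

*(a) every $z\in\mathcal H_{2m-1}$ equals $k(f)(\vec\kappa_m)$ for some $(0,m)$-embedding $k$ and some $f:\kappa_0^m\to\mathcal H_{m-1}$;*

*(b) there is a fine $\kappa_m$-complete ultrafilter on $P_{\kappa_m}(\mathcal H_{2m-1})$.*

*Proof.* Suppose $\vec\kappa_m$ is defined. Take a limit ordinal $\eta>\kappa_{m-1}^{++}$ and $j:V_\eta\to V_{\eta'}$ as above. Put $\kappa_{m+i}=j(\kappa_i)$ for $i<m$. Applying $j$ to a fine $\kappa_0$-complete ultrafilter on $P_{\kappa_0}(\mathcal H_{m-1})$ gives (b).

For increasing $m$-tuples of infinite cardinals $\vec\alpha,\vec\beta$ with $\alpha_{m-1}<\beta_0$, let $C(\vec\alpha,\vec\beta)$ be the set of all $k(g)(\vec\alpha)$ such that:

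- $k:H(\alpha_{m-1}^{++})\to H(\beta_{m-1}^{++})$ is elementary, with critical point $\alpha_0$ and $k(\vec\alpha)=\vec\beta$;
- $g\in\operatorname{dom}k$ is a function on $\alpha_0^m$.

Both $V_\eta$ and $V_{\eta'}$ compute the relevant sets $C$ correctly. Choose $f:\kappa_0^m\to\mathcal H_{m-1}$ with $f(\vec\alpha)\notin C(\vec\alpha,\vec\kappa_m)$ whenever this is possible. If (a) failed, elementarity would give $j(f)(\vec\kappa_m)\notin C(\vec\kappa_m,j(\vec\kappa_m))$. But $j\restriction\mathcal H_{m-1}$ witnesses the opposite. ∎

Fix such a sequence, let $\lambda=\sup_i\kappa_i$, and fix a large regular $\chi$.

**Lemma 2 (end-extension).** *Let $N\prec H(\chi)$ contain $\langle\kappa_i:i<\omega\rangle$, have size $\kappa_0^+$, include $\kappa_0^+$, and be closed under $\kappa_0$-sequences. For every $m\ge2$ there are a $(0,m)$-embedding $k$ and $N^*\prec\mathcal K_{2m-1}$ such that:*

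*(a) $N^*$ includes $N\cap\mathcal K_{2m-1}$ and $k''\mathcal K_{m-1}$, and is closed under $\kappa_0$-sequences;*

*(b) $N^*\cap\mathcal K_{m-1}\subseteq N$;*

*(c) $|N^*\cap\mathcal K_m|\le\kappa_0^+$;*

*(d) every element of $N^*$ belongs to $k(Z)$ for some $Z\subseteq\mathcal K_{m-1}$ of size at most $\kappa_0$.*

*Proof.* Let $\Omega$ be the set of functions from $\mathcal K_{2m-1}$ to itself. By GCH, $\Omega\subseteq\mathcal H_{2m-1}$, so there is a fine $\kappa_m$-complete ultrafilter $U$ on $P_{\kappa_m}(\Omega)$.

For each $A\in P_{\kappa_m}(\Omega)$ fix an enumeration $\langle g_\xi:\xi<|A|\rangle$ of $A$. By Lemma 1, write this enumeration as $k_A(f)(\vec\kappa_m)$. For $y\in\mathcal K_{m-1}$ define $h_y:\kappa_0^{m+1}\to\mathcal K_{m-1}$ by $h_y(\vec\alpha,\zeta)=f(\vec\alpha)(\zeta)(y)$, with value $\emptyset$ if this is not an element of $\mathcal K_{m-1}$. Then
$$g_\xi(k_A(y))=k_A(h_y)(\vec\kappa_m,\xi)\in k_A(\operatorname{ran}h_y).\tag{1}$$
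If this value lies in $\mathcal K_m=k_A(\mathcal K_0)$, we can represent it using a function into $\mathcal K_0$ in place of $h_y$. There are only $\kappa_0^+$ such functions. Hence
$$|\{g(k_A(y)):y\in\mathcal K_{m-1}\}\cap\mathcal K_m|\le\kappa_0^+\quad\text{for each }g\in A.\tag{2}$$

For $g\in\Omega$ put $E_A(g)=\{g(k_A(y)):y\in\mathcal K_{m-1}\}\cap\mathcal K_{m-1}$. This set has fewer than $\kappa_m$ possible values, so it takes a constant value $E(g)$ for $U$-almost all $A$. By fineness and (2), $|E(g)|\le\kappa_0^+$.

Choose $U$ and the map $A\mapsto k_A$ in $N$. For $g\in N\cap\Omega$ we then have $E(g)\in N$, and so $E(g)\subseteq N$. Since $|N|<\kappa_m$, there is $A\supseteq N\cap\Omega$ with $E_A(g)=E(g)$ for all $g\in N\cap\Omega$. Put $k=k_A$ and
$$N^*=\{g(k(y)):g\in N\cap\Omega,\ y\in\mathcal K_{m-1}\}.$$
Then (b) holds by the choice of $A$, (c) by (2), and (d) by (1).

Constant functions and the identity give the inclusions in (a). A sequence $\langle g_\xi(k(y_\xi)):\xi<\kappa_0\rangle$ from $N^*$ equals $g(k(\vec y))$, where $g(z)=\langle g_\xi(z(\xi)):\xi<\kappa_0\rangle$. This $g$ is in $N$, so $N^*$ is closed under $\kappa_0$-sequences. Composing with Skolem functions for $\mathcal K_{2m-1}$ that lie in $N$ shows that $N^*\prec\mathcal K_{2m-1}$. ∎

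## 3. Terms and shifts

Everything in this section takes place in $V$.

### Terms

By recursion on rank, a *term* is an ordinal-valued function whose domain is a set of pairs $(\xi,x)$, where $\xi$ is an ordinal and $x$ is a term. The empty function is a term. We call $\xi$ a *row*, and write $p^x$ for the partial function $\xi\mapsto p(\xi,x)$.

Let $I_i=[\kappa_i,\kappa_{i+1})$, and let $S_i$ be the set of terms in $V_{\kappa_i}$. Let $T_i$ be the set of partial functions from $I_i\times S_i$ to $\kappa_{i+1}$ of size at most $\kappa_i$, ordered by extension. It is $\kappa_i^+$-closed and has size $\kappa_{i+1}$.

For any term $x$, put $x_i=x\restriction(I_i\times S_i)$. Let $\mathbb T$ be the full-support product of the $T_i$, where we identify a condition $p$ with the term $\bigcup_ip_i$. We write $\mathbb T_{<i}$, $\mathbb T_{\ge i}$ and $\mathbb T_{[i,i')}$ for subproducts, and use the same subscripts for restrictions of conditions. Note that
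$$\mathbb T_{<i}\subseteq S_i.$$

For $p,q\in T_i$ let
$$[p\subseteq q]=\{x\in S_i:p^x\subseteq q^x\}.$$
For $a<i$ and $f:T_a\to T_i$, define the *master term* $M(f)\in T_i$ by
$$M(f)^x=\begin{cases}f(x_a)^x&\text{if }x_a\in T_a,\\ \emptyset&\text{otherwise,}\end{cases}\qquad x\in S_i.$$

A permutation $\rho$ of an ordinal, extended by the identity, acts on terms by the recursion
$$\rho p=\{((\rho(\xi),\rho x),\beta):p(\xi,x)=\beta\}.$$
This action respects composition, and $(\rho p)^{\rho x}=p^x\circ\rho^{-1}$. Say that $\rho$ *preserves* $\kappa$ if $\rho''\kappa=\kappa$. If $\rho$ preserves $\kappa_i$ and $\kappa_{i+1}$, then it permutes $S_i$ and $T_i$, and $(\rho x)_i=\rho(x_i)$ for all terms $x$. If it also preserves $\kappa_a$ and $\kappa_{a+1}$, then for $f:T_a\to T_i$,
$$\rho M(f)=M(\rho\circ f\circ\rho^{-1}).\tag{3}$$
Indeed, at $\rho x$ both sides give $f(x_a)^x\circ\rho^{-1}$ if $x_a\in T_a$, and $\emptyset$ otherwise.

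### Shifts

A *$(b,m)$-shift* is a pair $e=(\rho,k)$ such that:

- $k$ is a $(b,m)$-embedding;
- $\rho$ is a permutation of $\kappa_{b+2m-1}$ that is the identity on $\kappa_b$ and preserves $\kappa_i$ for $b+m\le i<b+2m$.

The permutations will serve only to make master terms compatible with a given condition in Section 5.

The *source levels* of $e$ are the $i$ with $b\le i<b+m-1$. For such $i$, the digits of $i+m$ are those of $i$ together with the new digit $m$. For $p\in T_i$ and $C\subseteq S_i$ put
$$e(p)=\rho\,k(p)\in T_{i+m},\qquad e(C)=\{\rho x:x\in k(C)\}\subseteq S_{i+m}.$$
Write $e|_i$ for the map $T_i\to T_{i+m}$. Both actions preserve inclusion. The action on sets preserves finite intersections, sends $S_i$ to $S_{i+m}$, and satisfies
$$e([p\subseteq q])=[e(p)\subseteq e(q)].\tag{4}$$

**Lemma 3.** *Let $v=(\rho,l)$ be a $(b,m)$-shift. In (a) and (b), let $i$ be a source level of $v$, let $a<i$, and let $f:T_a\to T_i$.*

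*(a) If $b\le a$, define $v*f=\rho\circ l(f)\circ\rho^{-1}:T_{a+m}\to T_{i+m}$. Then*
$$(v*f)\circ v|_a=v|_i\circ f\quad\text{and}\quad v(M(f))=M(v*f).$$
*The operation $f\mapsto v*f$ respects composition.*

*(b) If $a+1<b$, then $v(M(f))=M(v|_i\circ f)$.*

*(c) Let $e$ be a $(b',m')$-shift with $m'<m$ and $b\le b'<b+m$. Then there is a $(b'+m,m')$-shift $e'$ with $e'|_{c+m}=v*(e|_c)$ for all source levels $c$ of $e$.*

*Proof.* By elementarity, $l(f)(l(p))=l(f(p))$ and $l(M(f))=M(l(f))$. Together with (3) this gives (a). In (b), $l$ fixes $T_a$, and both $l$ and $\rho$ fix its elements. So $l(f)=l\circ f$, and (3) applies again.

For (c), write $e=(\sigma,k)$. Both $b'$ and $b+m$ are multiples of $2m'$, so $b'+2m'\le b+m$. Hence $\sigma,k\in\operatorname{dom}l$.

Let $k'=l(k)$. For each formula, the assertion that $k$ preserves it is first-order in $\operatorname{dom}l$. It follows that $k'$ is a $(b'+m,m')$-embedding. Put
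$$\tau=\rho^{-1}\restriction\kappa_{b'+m+m'-1},\qquad \sigma'=\rho\circ l(\sigma)\circ k'(\tau).$$
Each of the three factors preserves $\kappa_n$ for $b'+m+m'\le n<b'+m+2m'$. Below $\kappa_{b'+m}=\operatorname{crit}k'$, the map $k'(\tau)$ agrees with $\rho^{-1}$ and $l(\sigma)$ is the identity, so $\sigma'$ is the identity there. Thus $e'=(\sigma',k')$ is a $(b'+m,m')$-shift.

For $p\in T_{c+m}$ we have $k'(\tau)\,k'(p)=k'(\rho^{-1}p)$. Therefore
$$e'(p)=\rho\,l(\sigma)\,k'(\rho^{-1}p)=(v*(e|_c))(p).\qquad∎$$

## 4. The model

Force with $\mathbb T$, and identify the generic filter with its union $t$, a function on $\bigcup_i(I_i\times S_i)$. For $p\in\mathbb T$, genericity implies that $t\restriction\operatorname{dom}p$ is a condition. So for $p\in T_i$ the set $[p\subseteq t]:=[p\subseteq t\restriction\operatorname{dom}p]$ lies in $V$.

In $V[t]$ we define filters $\mathcal F_i$ on $P(S_i)^V$ and sets $G_i\subseteq T_i$, by recursion on $i$. All shifts are taken from $V$.

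- A $(b,m)$-shift $e$ is *live* at a source level $a$ if $M(e|_c)\in G_{c+m}$ for all $b\le c<a$. In that case $e|_a$ is a *step of length $m$* from $a$ to $a+m$.
- A *path* $w:T_a\to T_i$ is a composition of one or more steps whose lengths strictly decrease in the order of application. Let $D(w)$ be the set of these lengths. It consists of the digits of $i$ that are not digits of $a$.
- $\mathcal F_i$ is the filter, possibly improper, generated by $S_i$ and the *basic sets*
$$B(w,p)=[w(p)\subseteq M(w)],$$
where $w:T_a\to T_i$ is a path and $p\in G_a$.
- $G_i=\{p\in T_i:[p\subseteq t]\in\mathcal F_i\}$.

The recursion is legitimate because $\mathcal F_i$ depends only on $\langle G_c:c<i\rangle$. Put
$$G=\{p\in\mathbb T:\forall i\ p_i\in G_i\},\qquad W=V[G].$$
The set $G$ contains every condition included in $t$, and it is closed under weakening conditions.

**Lemma 4.** *If a $(b,m)$-shift $e$ is live at $a$ and $M(e|_a)\in G_{a+m}$, then $e''G_a\subseteq G_{a+m}$. In particular, if $e$ is live at $i$, this inclusion holds whenever $b\le a<i$.*

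*Proof.* For $p\in G_a$, the set $[e(p)\subseteq t]$ includes $B(e|_a,p)\cap[M(e|_a)\subseteq t]$, which is in $\mathcal F_{a+m}$. ∎

**Lemma 5.** *Let $B(w,p)$ be a basic set at level $i$, and let $v$ be a $(b,m)$-shift that is live at $i$. Then $v(B(w,p))$ is a basic set $B(w',p')$ at level $i+m$, where*
$$D(w')=\begin{cases}D(w)&\text{if }m>\max D(w),\\ D(w)\cup\{m\}&\text{if }m<\max D(w).\end{cases}$$

*Proof.* Let $w$ start at level $a$. The two cases are exhaustive, since $m$ is not a digit of $i$.

*Case 1: $m>\max D(w)$.* The numbers $a$ and $i$ have the same digits $\ge m$, so $a\ge b$. We claim that $v*w$ is a path with the same lengths as $w$.

Let $e|_n$ be a step of $w$, where $e$ is a $(b',m')$-shift. Then $m'<m$ and $b\le b'<b+m$. Take $e'$ from Lemma 3(c). For $b'\le c<n$ we have $M(e|_c)\in G_{c+m'}$ and $c+m'<n+m'\le i$. Lemmas 3 and 4 therefore give
$$M(e'|_{c+m})=v(M(e|_c))\in G_{c+m'+m}.$$
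So $e'$ is live at $n+m$, and $v*(e|_n)$ is a step of length $m'$. This proves the claim.

By Lemma 4, $v(p)\in G_{a+m}$. By (4) and Lemma 3(a), $v(B(w,p))=B(v*w,v(p))$.

*Case 2: $m<\max D(w)$.* Now $a\le i-2m<b-m$, so $a+1<b$. By (4) and Lemma 3(b), $v(B(w,p))=B(v|_i\circ w,p)$. It remains to see that $v|_i\circ w$ is a path.

This is immediate if all lengths in $w$ exceed $m$. Otherwise write $w=w_1\circ w_0$, where $w_0:T_a\to T_n$ consists of the steps longer than $m$, and $w_1$ of the shorter ones. As in Case 1, $n\ge b$ and $v*w_1$ is a path with the same lengths as $w_1$. Also $v$ is live at $n$. So
$$v|_i\circ w=(v*w_1)\circ v|_n\circ w_0$$
is a composition of steps of strictly decreasing lengths. ∎

**Lemma 6.** *Every $\mathcal F_i$ is proper.*

*Proof.* Fix $i$. Call $C\subseteq S_i$ *large* if there is $r\in\mathbb T_{<i}$ with $r\subseteq t$ such that $C$ contains every $x\in\mathbb T_{<i}$ with $r\subseteq x\subseteq t$. The large sets form a proper filter, so it suffices to show that every basic set $B(w,p)$ at level $i$ is large.

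We use downward induction on the *weight*
$$\|w\|=\sum_{d\in D(w)}\frac1d,$$
which takes only finitely many values on paths ending at $i$.

Let $w:T_a\to T_i$ and $p\in G_a$, and put $q=t\restriction\operatorname{dom}p$. Then $[p\subseteq q]\in\mathcal F_a$, so it includes the intersection of finitely many (possibly no) basic sets at level $a$.

Let $B(u,s)$ be one of them, and let $d^*=\max D(u)$. Apply the steps of $w$ to $B(u,s)$ in turn. By Lemma 5, the result is a basic set $B(u',s')$ at level $i$ with
$$D(u')=D(u)\cup\{d\in D(w):d<d^*\}.$$
The sets $D(u)$ and $D(w)$ are disjoint, because $D(u)$ consists of digits of $a$. Since the lengths are distinct powers of $2$,
$$\|u'\|-\|w\|\ \ge\ \frac1{d^*}-\sum_{d\in D(w),\ d>d^*}\frac1d\ >\ 0.$$
So $B(u',s')$ is large by the induction hypothesis.

By (4), $[w(p)\subseteq w(q)]$ includes the intersection of these finitely many large sets, and hence is large. Now let $x\in\mathbb T_{<i}$ belong to this set and satisfy $q\subseteq x_a$. Then
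$$w(p)^x\subseteq w(q)^x\subseteq w(x_a)^x=M(w)^x.$$
Since $q\subseteq t$, this shows that $B(w,p)$ is large. ∎

**Lemma 7.** *$W$ and $V[t]$ have the same cardinals, and $W$ satisfies GCH. Their cardinals in the interval $(\kappa_0,\lambda)$ are exactly the $(\kappa_i^+)^V$ for $i<\omega$.*

*Proof.* Successors in this proof are computed in $V$. The forcing $\mathbb T_{<i}$ has size at most $\kappa_i$, and $\mathbb T_{\ge i}$ is $\kappa_i^+$-closed. By Easton's lemma, $\kappa_i^+$ is preserved and every subset of $\kappa_i$ in $V[t]$ is added by $\mathbb T_{<i}$. In particular, $2^{\kappa_i}=\kappa_i^+$ in $V[t]$.

For $\xi\in[\kappa_i,\kappa_i^+)$ and $\beta<\kappa_{i+1}$, let $c_{\xi,\beta}\in T_i$ be the function on $\{\xi\}\times S_i$ with constant value $\beta$. By Lemma 6, for each $\xi$ there is at most one $\beta$ with $c_{\xi,\beta}\in G_i$. By density, for each $\beta$ there is $\xi$ with $c_{\xi,\beta}\subseteq t$. So $W$ contains a partial surjection from $\kappa_i^+$ onto $\kappa_{i+1}$.

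The forcing $\mathbb T$ adds no $\kappa_0$-sequences. In $V[t]$ the cardinal $\lambda$ is a strong limit, so $2^\lambda=\lambda^\omega$. Hence $\lambda^+$ is preserved and equals $2^\lambda$. As $|\mathbb T|=\lambda^+$, cardinals and GCH are preserved above $\lambda$ as well.

Thus $V[t]$ satisfies GCH and has the same cardinals as its inner model $W$. It follows that $W$ satisfies GCH. ∎

**Lemma 8.** *Let $p\in G$, and let $t'$ be obtained from $t$ by overwriting it with $p$ on $\operatorname{dom}p$. Then $t'$ is $\mathbb T$-generic, $V[t']=V[t]$, and $t'$ yields the same set $G$.*

*Proof.* Overwriting is an isomorphism, in $V$, between the cones below $t\restriction\operatorname{dom}p$ and below $p$. This gives the first two assertions.

If $t$ and $t'$ yield the same $G_c$ for all $c<i$, then they yield the same $\mathcal F_i$. They agree on $I_i\times[p_i\subseteq t]$, and $[p_i\subseteq t]\in\mathcal F_i$. So they yield the same $G_i$. ∎

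## 5. Sets with few colours

**Proposition 9.** *Let $\gamma<\lambda$, and let $F:[\lambda]^{<\omega}\to\gamma$ be in $W$. Then there is $X\subseteq\lambda$ in $V$, of size $\lambda$, with $|F''[X]^{<\omega}|\le\kappa_0^+$.*

By Lemma 7, it does not matter whether these cardinalities are computed in $W$ or in $V[t]$.

*Proof.* We may assume $\gamma=\kappa_{m_0-1}$ for some $m_0\ge2$.

Every element of $V[G]$ is definable in $V[t]$ from $G$ and a parameter in $V$. Fix such a definition of $F$. Let $\dot F$ name the object so defined if it is a function $[\lambda]^{<\omega}\to\gamma$, and the zero function otherwise. By Lemma 8, overwriting a generic with an element of its set $G$ does not change the value of $\dot F$. Hence, for every generic $t$,
$$r\in G\ \text{ and }\ r\Vdash\dot F(c)=\beta\quad\Longrightarrow\quad\dot F^t(c)=\beta.\tag{5}$$

Suppose towards a contradiction that $p\in\mathbb T$ forces that there is no suitable $X$ for $\dot F$. We shall find $X\in V$ and a condition $q$ forcing both that $p\in G$ and that $X$ is suitable. Overwriting a generic that includes $q$ with $p$ then gives a contradiction.

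**Step 1: codes.** For $i\ge m_0-1$, an *$i$-code* is a set
$$R\subseteq\mathbb T_{<i}\times[\kappa_i]^{<\omega}\times\gamma$$
in $V$ such that, for each $c\in[\kappa_i]^{<\omega}$, the set $\{r:\exists\beta\ (r,c,\beta)\in R\}$ is dense and open. Every $i$-code lies in $\mathcal K_i$.

In a generic extension, $R$ *computes* $f:[\kappa_i]^{<\omega}\to\gamma$ if $f(c)=\beta$ whenever $(r,c,\beta)\in R$ and $r\in G$. By genericity, a code computes at most one function.

Let $R$ be an $i'$-code, $m_0-1\le i<i'$, $d\in[\kappa_{i'}]^{<\omega}$ and $s\in\mathbb T_{[i,i')}$. Put
$$R^{s,d}=\{(r,c,\beta)\in\mathbb T_{<i}\times[\kappa_i]^{<\omega}\times\gamma:(r\cup s,\,c\cup d,\,\beta)\in R\}.$$
We use two facts.

(i) The set of $s$ for which $R^{s,d}$ is an $i$-code is dense and open. Indeed, for each of the $\kappa_i$ pairs $(r,c)$, there is a dense open set of $s$ such that $(r'\cup s,c\cup d,\beta)\in R$ for some $r'\supseteq r$ and some $\beta$. These sets can be intersected because $\mathbb T_{[i,i')}$ is $\kappa_i^+$-closed.

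(ii) If $R$ computes $f$, $s\in G$, and $R^{s,d}$ is a code, then $R^{s,d}$ computes $c\mapsto f(c\cup d)$.

By the argument for (i), we can extend $p_{\ge i}$ so that
$$R_i=\{(r,c,\beta)\in\mathbb T_{<i}\times[\kappa_i]^{<\omega}\times\gamma:r\cup p_{\ge i}\Vdash\dot F(c)=\beta\}$$
is an $i$-code. This property persists when $p$ is extended further. After countably many extensions we may assume it for all $i\ge m_0-1$. By (5), if $p\in G$ then $R_i$ computes $\dot F^t\restriction[\kappa_i]^{<\omega}$.

**Step 2: the set $X$.** Take $N$ as in Lemma 2 containing $p$ and all the $R_i$. For each $m\ge m_0$, let $k_m$ and $N_m$ be the embedding and the structure given by that lemma. Put
$$X_m=k_m''[\kappa_0,\kappa_{m-1})\subseteq N_m\cap[\kappa_m,\kappa_{2m-1}),\qquad X=\bigcup_{m\ge m_0}X_m.$$
Then $X\in V$ and $|X|=\lambda$.

**Step 3: the condition $q$.** We build an increasing sequence of conditions $q^m\in\mathbb T_{<m-1}$ for $m\ge m_0$, starting with $q^{m_0}=p_{<m_0-1}$. Suppose $q^m$ is given.

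First consider level $m-1$. By Lemma 2(c), $N_m$ contains at most $\kappa_0^+$ dense open subsets of $T_{m-1}$. Since $N_m$ is closed under $\kappa_0$-sequences, we can meet them all with an increasing $\kappa_0^+$-sequence of conditions in $N_m$, starting from $p_{m-1}$. Its union $s_m$ is in $T_{m-1}$, because $\kappa_0^+\le\kappa_{m-1}$.

Next consider $u=p_{[m,2m-1)}\in N_m$. We have $k_m(\mathbb T_{<m-1})=\mathbb T_{[m,2m-1)}$. So Lemma 2(d) gives $Z\subseteq\mathbb T_{<m-1}$ of size at most $\kappa_0$ with $u\in k_m(Z)$.

For each $z\in Z$ choose a permutation $\pi_z$ of $\kappa_{m-1}$ that is the identity on $\kappa_0$ and preserves each $\kappa_c$ for $c<m$. Choose these so that $q^m$ and the conditions $\pi_zz$ use pairwise disjoint sets of rows. This is possible because a condition uses at most $\kappa_c$ of the $\kappa_{c+1}$ rows in $I_c$. Put
$$\bar u=\bigcup_{z\in Z}\pi_zz\in\mathbb T_{<m-1},\qquad \pi=k_m(\langle\pi_z:z\in Z\rangle)(u)\in N_m.$$
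By elementarity, $\pi u\subseteq k_m(\bar u)$. Let $\rho_m=\pi^{-1}\in N_m$. Then $e_m=(\rho_m,k_m)$ is a $(0,m)$-shift. Applying it to conditions in $\mathbb T_{<m-1}$ level by level, we have
$$p_{[m,2m-1)}\subseteq e_m(\bar u).\tag{6}$$
Define
$$q^{2m}=q^m\cup\bar u\cup s_m\cup\bigcup_{c<m-1}M(e_m|_c).$$
The pieces use disjoint sets of rows, so $q^{2m}\in\mathbb T_{<2m-1}$. Finally, let $q=\bigcup_mq^m\in\mathbb T$.

From now on let $t\supseteq q$ be generic, and write $F=\dot F^t$. All the master terms of $e_m$ are included in $t$, so Lemma 4 gives
$$e_m(r)\in G\quad\text{for all }r\in G\cap\mathbb T_{<m-1}.\tag{7}$$
By (6) and (7), $p_{[m,2m-1)}\in G$ for every $m\ge m_0$. At all other levels, $p$ is included in $q$. Therefore $p\in G$.

**Step 4: counting colours.**

*Claim.* Let $m\ge m_0$, let $R\in N$ be a $(2m-1)$-code computing $f$, and let $d\in[X_m]^{<\omega}$. Then some $(m-1)$-code in $N$ computes $c\mapsto f(c\cup d)$.

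To prove the claim, let $D$ be the set of $s\in\mathbb T_{[m,2m-1)}$ such that $R^{\rho_ms,d}$ is an $m$-code. It belongs to $N_m$. By (i) it is dense and open, since $\rho_m$ acts as an automorphism of $\mathbb T_{[m,2m-1)}$.

By Lemma 2(d), $D\in k_m(\mathcal Z)$ for some family $\mathcal Z$ of at most $\kappa_0$ dense open subsets of $\mathbb T_{<m-1}$. This forcing is $\kappa_0^+$-closed, so there is $r\subseteq t$ in $\bigcap\mathcal Z$. Then $k_m(r)\in D$.

Let $s=e_m(r)$. We have $s\in N_m$, and $s\in G$ by (7). By (ii), $R'=R^{s,d}$ is an $m$-code in $N_m$ computing $c\mapsto f(c\cup d)$.

By (i) and the choice of $s_m$, there is $s'\in N_m\cap T_{m-1}$ with $s'\subseteq s_m\subseteq t$ such that $(R')^{s',\emptyset}$ is an $(m-1)$-code. By (ii) it computes the required function. It lies in $N_m\cap\mathcal K_{m-1}$, and hence in $N$ by Lemma 2(b). This proves the claim.

Now let $a\in[X]^{<\omega}$, and choose $m\ge m_0$ with $a\subseteq\kappa_{2m-1}$. Start with $R_{2m-1}\in N$ and apply the claim successively to
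$$a\cap X_m,\quad a\cap X_{m/2},\quad\dots,\quad a\cap X_{m_0}.$$
We obtain an $(m_0-1)$-code in $N$ computing a function whose value at $\emptyset$ is $F(a)$. Each code computes at most one function, so
$$|F''[X]^{<\omega}|\le|N|=\kappa_0^+.$$
Thus $q$ and $X$ are as required. ∎

## 6. Proof of the theorem

Let $h$ be generic over $W$ for $\operatorname{Col}(\omega,\kappa_0^+)$. By Lemma 7, $W[h]$ satisfies GCH, and in it $\aleph_i=(\kappa_i^+)^V$ for $1\le i<\omega$. So $\lambda=\aleph_\omega$ in $W[h]$.

Let $\gamma<\lambda$, and let $\dot F\in W$ be a name for a function $[\lambda]^{<\omega}\to\gamma$. In $W$, define
$$F^*(a)=\{(r,\beta)\in\operatorname{Col}(\omega,\kappa_0^+)\times\gamma:r\Vdash\dot F(a)=\beta\}.$$
Since $\lambda$ is a strong limit in $W$, this function has fewer than $\lambda$ possible values. By Proposition 9 there is $X\subseteq\lambda$ of size $\lambda$ such that $F^*$ takes at most $\kappa_0^+$ values on $[X]^{<\omega}$.

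The value $\dot F^h(a)$ is determined by $F^*(a)$ and $h$, and $(\kappa_0^+)^V$ is countable in $W[h]$. So $\dot F^h$ takes only countably many values on $[X]^{<\omega}$. Hence $\aleph_\omega$ is Rowbottom in $W[h]$. ∎
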